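\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\Tr{{\rm Tr}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{A square-root exponent for the number of \\ number fields of bounded discriminant and small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there are $O_n(X^{\frac23\sqrt{n+4}})$ number fields of degree $n$ and absolute discriminant less than $X$. A slightly sharper form of this estimate improves on the bounds of Schmidt and of Bhargava, Shankar, and Wang in every degree $n\geq 7$. In degree $94$, the exponent falls from about $24$ to $6.6$. The proof counts pairs of small algebraic integers by a determinant method on the space of configurations of $n$ points in the plane.
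\end{abstract}

\section{Introduction}

Let $N_n(X)$ be the number of fields of degree $n\geq2$ over $\Q$, taken up to isomorphism, whose discriminant is less than $X$ in absolute value. Schmidt~\cite{Sch} showed that $N_n(X)\ll_n X^{(n+2)/4}$. In small degrees, his exponent was lowered in 2022 by Anderson et al.~\cite{AGH} and by Bhargava, Shankar, and Wang~\cite{BSW}. The stronger of the two results reads as follows:

\begin{theorem}[Bhargava--Shankar--Wang]\label{thBSW}
If $n\geq 6$ and $g=\lfloor\frac{n-1}{2}\rfloor$, then
\[
N_n(X)\ll_{n,\epsilon} X^{\frac{n+2}{4}-\frac{1-2^{-2g}}{2n-2}+\epsilon}.
\]
\end{theorem}

The true exponent is expected to be $1$, as was proved for $n=3$ by Davenport and Heilbronn~\cite{DH} and for $n=4,5$ by Bhargava~\cite{B4,B5}. In large degrees, the work of Ellenberg--Venkatesh~\cite{EV}, Couveignes~\cite{Cou}, and Lemke Oliver--Thorne~\cite{LT} has led to the exponent $1.564(\log n)^2$. Even in its sharpest form, however, the bound of \cite{LT} overtakes Schmidt's only from $n=95$ onwards. For $6\leq n\leq 94$, all the exponents just mentioned exceed $(n+2)/4-1/10$.

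Our purpose is to replace this linear growth by square-root growth, with a constant small enough to matter in low degrees.

\begin{theorem}\label{thmain}
For every $n\geq 2$, we have
\[
N_n(X)\ll_n X^{\frac23\sqrt{n+4}}.
\]
\end{theorem}

The proof gives a little more, and it applies over any base field. Let $\beta(t)=\frac12(\sqrt{8t+9}-3)$, so that $\beta(t)(\beta(t)+3)=2t$, and put
\begin{equation}\label{eqtheta}
q_{n,i}=\min\bigl\{\sqrt i,\ \beta(i),\ \beta(\lceil n/2\rceil+1)\bigr\},
\qquad
\theta_n=\frac1{2n-2}\sum_{i=2}^n\Bigl(q_{n,i}+\frac{i}{q_{n,i}}\Bigr).
\end{equation}
We will see that $\theta_n<\frac23\sqrt{n+4}$.

\begin{theorem}\label{threl}
Let $K_0$ be a number field and let $n\geq 6$. The number of degree $n$ extensions of $K_0$ with absolute discriminant less than $X$ is $O_{K_0,n,\epsilon}(X^{\theta_n+\epsilon})$.
\end{theorem}

Some of the resulting exponents, rounded up, are shown below.
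\begin{center}\small
\begin{tabular}{l|ccccccccc}
$n$ & 7 & 8 & 10 & 12 & 16 & 20 & 32 & 50 & 94\\ \hline
Theorem \ref{thBSW} & 2.17 & 2.43 & 2.95 & 3.46 & 4.47 & 5.48 & 8.49 & 12.99 & 24.00\\
Theorems \ref{thmain} and \ref{threl} & 2.14 & 2.26 & 2.45 & 2.63 & 2.95 & 3.24 & 4.00 & 4.90 & 6.60
\end{tabular}
\end{center}

\begin{remark}{\em
{\bf (a)} These results fall short of the conjectured exponent $1$, and of any exponent independent of $n$. They give nothing new for $n=6$. Our exponent is below $1.564(\log n)^2$ for $7\leq n\leq 10^4$, but the bound of \cite{LT} is stronger once $n$ is sufficiently large.

{\bf (b)} No condition is placed on the Galois group, the signature, or the shape of the ring of integers. Unlike in \cite{BSW}, the imprimitive fields cannot be left to Schmidt's estimate $O(X^{(n+4)/8})$, which is too large for most $n$. We treat them together with the primitive ones.
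}\end{remark}

\paragraph*{Methods.}
Let $H=X^{1/(2n-2)}$. Schmidt attaches to a primitive field $K$ an integer $x\in\cO_K$ of trace zero and size $O(H)$. Its conjugates are $n$ points on a line, and their $i$th elementary symmetric function can be chosen in $O(H^i)$ ways. This gives the exponent $\frac{1}{2n-2}\sum_{i=2}^n i$.

Following Ellenberg and Venkatesh~\cite{EV}, we attach to $K$ more than one integer. The conjugates of a pair $(x,y)$ are $n$ points in the plane. Lemke Oliver and Thorne~\cite[Theorem 1.2]{LT} count such pairs by prescribing $2n$ of the traces $\Tr(x^iy^j)$, and they obtain an exponent of about $\frac83\sqrt n$. In \cite[\S5]{LT} they point out two sources of loss: most prescribed values of the traces should come from no field of degree $n$, and general position is secured only by using the longest vectors in a reduced basis of $\cO_K$. We address both.

For the first, we use all symmetric functions of the $n$ points at once, through the determinant method of Bombieri--Pila~\cite{BP} in the $p$-adic form due to Heath-Brown~\cite{HB}. One application of that method lowers the dimension by only one. Our varieties have dimension $2n-2$, so we cannot afford a fresh modulus at every step. The following theorem allows essentially one modulus to serve for all the steps. Give the coordinates of $\A^M$ positive real weights $\omega_1,\ldots,\omega_M$. For a variety $W\subset\A^M$ over $\C$, let $h_W(t)$ be the dimension of the space of functions on $W$ spanned by the monomials of weight at most $t$.

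\begin{theorem}\label{thdet}
Fix an irreducible variety $Y\subset\A^M$ of dimension $d$, positive numbers $C,w_1,\ldots,w_d$, and a function $c:\Z_{>0}\to\R_{\geq0}$. Let $X\geq1$, and let $S\subset Y\cap\Z^M$ be a set of points $s$ with $|s_i|\leq CX^{\omega_i}$ for all $i$. Suppose that every irreducible subvariety $W\subset Y$ that meets $S$ and has dimension $k\geq1$ satisfies
\begin{equation}\label{eqhyp}
h_W\bigl(t+c(\deg W)\bigr)\geq\frac{t^k}{k!\,w_1\cdots w_k}\qquad\mbox{for all }t\geq0.
\end{equation}
Then $\#S\ll_\epsilon X^{w_1+\cdots+w_d+\epsilon}$, where the implied constant is independent of $S$ and $X$.
\end{theorem}

The proof compares the auxiliary varieties attached to neighbouring moduli. This idea is due to Salberger, who used it for surfaces (see \cite{Sal}). We iterate it with random moduli.

To verify \eqref{eqhyp}, we introduce the $n$ points one at a time, following a stabilizer chain of the Galois group. (Lemke Oliver~\cite{LO} uses such chains to construct invariants of low degree.) When $i$ points remain, the next one costs $H^{2\sqrt i}$ in place of Schmidt's $H^i$, provided that the points do not crowd onto a curve of low degree. The exponent is then about $\frac1{2n-2}\sum_{i=2}^n 2\sqrt i\approx\frac23\sqrt n$.

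This proviso is weak enough to deal with the second loss as well. It suffices, at a small cost, to take for $x$ a shortest vector and for $y$ a general combination of the shorter half of a reduced basis. The product of the sizes of $x$ and $y$ is then $O(H^2)$, however skew the lattice may be.

\paragraph*{Organization.} Theorem~\ref{thdet} is proved in \S2. In \S3, we apply it to count Galois-stable configurations of points in the plane. In \S4, we construct the integers $x$ and $y$. Theorems~\ref{thmain} and~\ref{threl} are deduced in \S5.

\section{The number of integer points on a variety whose subvarieties have large Hilbert functions}

In this section, we prove Theorem~\ref{thdet}, whose notation and hypotheses we keep throughout. Besides B\'ezout's inequality, we use one standard fact. An irreducible variety $W\subset\A^M$ is the common zero set of the polynomials of degree at most $\deg W$ that vanish on it, and the differentials of these polynomials have rank $M-\dim W$ at a general point of $W$. (One uses the equations of general linear projections of $W$; see \cite[proof of Theorem 1]{Mum}.)

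Fix a large integer $L$. Implied constants may depend on $L$ and on the fixed data, and we may assume that $X$ is large. Put
\[
P=X^{1/L^2},\qquad e_i=\lceil Lw_i\rceil+1\quad(1\leq i\leq d).
\]
A {\it test} is a tuple $\tau=(p,\ell_1,\ldots,\ell_d)$, where $p\in(P,2P]$ is prime and the $\ell_i$ are linear forms on $\A^M$ with coefficients in $\{0,\ldots,p-1\}$. A {\it random test} is obtained by choosing $p$ uniformly, and then the coefficients uniformly and independently. Two points $s,s'\in S$ {\it agree} at $\tau$ if
\[
s\equiv s'\pmod p\qquad\mbox{and}\qquad \ell_i(s)\equiv\ell_i(s')\pmod{p^{e_i}}\quad(1\leq i\leq d).
\]
Let $W\subset Y$ be irreducible of dimension $k\geq 1$, and let $s\in S\cap W$. We say that $\tau$ is {\it good for} $(W,s)$ if there are integer polynomials $g_1,\ldots,g_{M-k}$ vanishing on $W$ such that the Jacobian determinant of $(\ell_1,\ldots,\ell_k,g_1,\ldots,g_{M-k})$ at $s$ is prime to $p$.

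The first lemma is the usual determinant estimate, with unequal precision in the different directions.

\begin{lemma}\label{lemdet}
Let $W\subset Y$ be irreducible of dimension $k\geq1$ and degree at most $\delta$, and let $X$ be large in terms of $\delta$. Let $\tau_1,\ldots,\tau_L$ be tests with distinct primes. Suppose that the points of a set $A\subset S\cap W$ agree with one another at each $\tau_j$, and that each $\tau_j$ is good for $(W,s)$ for all $s\in A$. Then some polynomial of degree $O_\delta(1)$ vanishes on $A$ but not on $W$.
\end{lemma}

\begin{proof}
We may assume that $A$ contains a point $s_0$. Put $w=(w_1\cdots w_k)^{1/k}$. By \eqref{eqhyp}, there are monomials $f_1,f_2,\ldots$, linearly independent on $W$, such that $f_j$ has weight at most $w(k!j)^{1/k}+O_\delta(1)$. Let $R$ be a positive integer and put $\Sigma=\sum_{j\leq R}(k!j)^{1/k}$. Let $\cD$ be the determinant of the values of $f_1,\ldots,f_R$ at any $R$ points of $A$. It is an integer, and
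\begin{equation}\label{equpper}
|\cD|\ll_{R,\delta}X^{w\Sigma+O_\delta(R)}.
\end{equation}

Let $(p,\ell_1,\ldots,\ell_d)$ be one of the tests. The map $(\ell_1,\ldots,\ell_k,g_1,\ldots,g_{M-k})$ has a formal inverse at $s_0$ with coefficients in $\Z_p$, valid on the residue class of $s_0$ modulo $p$. The $g_i$ vanish on $A$. Hence each $f_j$ is given on $A$ by a power series over $\Z_p$ in the $k$ quantities $\ell_i(s-s_0)\in p^{e_i}\Z$. Let $\nu_1\leq\nu_2\leq\cdots$ be the values of $e_1a_1+\cdots+e_ka_k$ for $a\in\Z_{\geq0}^k$, listed with multiplicity. When $\cD$ is expanded by multilinearity, each nonzero term involves $R$ distinct exponent vectors $a$. Thus $p^{\nu_1+\cdots+\nu_R}$ divides $\cD$.

The unit cubes based at the first $j$ exponent vectors lie in the simplex of all $a\in\R_{\geq0}^k$ with $\sum e_ia_i\leq\nu_j+e_1+\cdots+e_k$. Comparing volumes, and using the superadditivity of the geometric mean, we get
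\[
\nu_j\geq(k!\,j\,e_1\cdots e_k)^{1/k}-O(1)\geq(Lw+1)(k!j)^{1/k}-O(1).
\]
The $L$ primes are distinct, so either $\cD=0$ or
\begin{equation}\label{eqlower}
|\cD|\geq X^{(w+1/L)\Sigma-O(R)}.
\end{equation}
Since $\Sigma/R\to\infty$ with $R$, we may fix $R=O_\delta(1)$ so that \eqref{equpper} and \eqref{eqlower} are incompatible for large $X$. Then every such $\cD$ vanishes, and so a nontrivial linear combination of $f_1,\ldots,f_R$ vanishes on $A$.
\end{proof}

The second lemma shows that a test chosen independently of $W$ is almost always good.

\begin{lemma}\label{lemgood}
Let $W\subset Y$ be irreducible of dimension $k\geq1$ and degree at most $\delta$. There is a polynomial $f_W$ of degree $O_\delta(1)$, not vanishing on $W$, with the following property. For each $s\in S\cap W$ with $f_W(s)\neq0$, a random test is good for $(W,s)$ with probability $1-O_\delta(P^{-1}\log P)$.
\end{lemma}

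\begin{proof}
If some polynomial of degree at most $\delta$ vanishes on $S\cap W$ but not on $W$, we take it for $f_W$. Otherwise, the space $I$ of polynomials of degree at most $\delta$ vanishing on $W$ is cut out by evaluation at the points of $S\cap W$. By Cramer's rule, $I$ then has a basis of integer polynomials with coefficients at most $X^{O_\delta(1)}$ in absolute value.

Choose $M-k$ members of this basis whose differentials are independent at a general point of $W$. Let $f_W$ be a maximal minor of their Jacobian matrix that does not vanish on $W$ (or $f_W=1$ if $k=M$). If the integer $f_W(s)$ is nonzero, it has $O_\delta(1)$ prime factors larger than $P$. For every other prime $p\in(P,2P]$, the $M-k$ differentials at $s$ remain independent modulo $p$, and $\ell_1,\ldots,\ell_k$ complete them to a basis with probability at least $1-k/p$.
\end{proof}

The varieties produced by Lemma~\ref{lemdet} do depend on the tests, so the two lemmas cannot be combined directly. We get around this by omitting one test at a time. If the resulting varieties differ, we intersect them. If they coincide, then their common value could have been found without any given one of the tests, and Lemma~\ref{lemgood} applies to each test in turn.

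\medskip
\noindent{\bf Proof of Theorem \ref{thdet}:}
Fix a polynomial $f_W$ as in Lemma~\ref{lemgood} for every $W$, taking $\delta=\deg W$. Choose independent random tests $\tau_1,\ldots,\tau_{L+d}$. For $T\subset\{1,\ldots,L+d\}$, a {\it $T$-cell} is a class of points of $S$ that agree at $\tau_i$ for all $i\in T$. For $0\leq j\leq d$ and $\#T=L+j$, we construct a partially defined map $s\mapsto W_T(s)$ on $S$, depending only on the tests indexed by $T$, such that:
\begin{itemize}
\item[(i)] $W_T(s)$ is an irreducible subvariety of $Y$ through $s$, of dimension at most $d-j$ and degree $O(1)$;
\item[(ii)] $W_T$ takes $O(1)$ values on each $T$-cell;
\item[(iii)] for each $s\in S$, the probability that $W_T(s)$ is undefined is $O(P^{-1}\log P)$.
\end{itemize}

For $j=0$, take $W_T(s)=Y$. Now let $j\geq1$. We leave $W_T(s)$ undefined unless the tests indexed by $T$ have distinct primes and all the varieties $W_{T\setminus\{i\}}(s)$, for $i\in T$, are defined. If one of these varieties has dimension at most $d-j$, we take it for $W_T(s)$. If not, and two of them are distinct, we take a component through $s$ of their intersection.

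Otherwise they are all equal to one variety $W$ of dimension $d-j+1$. If $f_W(s)=0$, we take a component through $s$ of $W\cap\{f_W=0\}$. Suppose instead that $f_W(s)\neq0$, and that $\tau_i$ is good for $(W,s)$ for every $i\in T$. Let $A$ be the set of all points of the same $T$-cell that lead to this case with the same $W$. Lemma~\ref{lemdet} gives a polynomial $f$ vanishing on $A$ but not on $W$, and for each point of $A$ we take a component of $W\cap\{f=0\}$ through it. In the remaining case, $W_T(s)$ is undefined.

Properties (i) and (ii) follow by induction from B\'ezout's inequality, since a $T$-cell lies in a single $(T\setminus\{i\})$-cell for each $i$. For (iii), only the remaining case needs comment. There, for some $i\in T$, the variety $W=W_{T\setminus\{i\}}(s)$ has positive dimension and satisfies $f_W(s)\neq0$, while $\tau_i$ is not good for $(W,s)$. Since $\tau_i$ is independent of $W_{T\setminus\{i\}}(s)$, Lemma~\ref{lemgood} bounds the probability of this event by $O(P^{-1}\log P)$.

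Finally, take $T=\{1,\ldots,L+d\}$. By (iii), the tests can be chosen so that $W_T$ is defined on at least half of $S$. By (i), $W_T(s)=\{s\}$ wherever it is defined, so by (ii) each $T$-cell contains $O(1)$ such points. The number of $T$-cells is at most
\[
(2P)^{(L+d)(M+e_1+\cdots+e_d)}\ll X^{(1+d/L)(w_1+\cdots+w_d+(M+2d)/L)}.
\]
Taking $L$ large in terms of $\epsilon$ proves the theorem. $\Box$

\section{The number of Galois-stable configurations of points in the plane}

We now apply Theorem~\ref{thdet} to the quotient of a space of planar configurations by a permutation group. Write a point of $(\A^2)^N$ as $z=(z_1,\ldots,z_N)$, where $z_i=(x_i,y_i)$. We fix the following data:
\begin{itemize}
\item a subgroup $\Gamma\subset S_N$, acting by permuting the $z_i$; we write $\Omega_i$ for the orbit of $i$ under the subgroup of $\Gamma$ fixing each of $1,\ldots,i-1$;
\item positive weights $a_i$ and $b_i$ for $x_i$ and $y_i$, constant on the orbits of $\Gamma$;
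\item a $\Gamma$-stable linear subspace $V\subset(\A^2)^N$ and a set $J\subset\{1,\ldots,N\}$ such that, for $i\notin J$, the functions $x_i$ and $y_i$ on $V$ are linear combinations of the coordinates of $z_1,\ldots,z_{i-1}$;
\item positive numbers $u_i,v_i$, for $i\in J$, satisfying
\begin{equation}\label{equv}
u_iv_i\geq a_ib_i\,\#\Omega_i.
\end{equation}
\end{itemize}
The {\it $(a,b)$-degree} of a polynomial in $x$ and $y$ is its degree when $x$ and $y$ have weights $a$ and $b$. We call $z\in V(\C)$ {\it admissible} if:
\begin{itemize}
\item[(A1)] for every $i$, the numbers $x_j$ with $j\in\Omega_i$ are distinct;
\item[(A2)] for every $i\in J$, a nonzero polynomial of $(a_i,b_i)$-degree $e$ vanishes at no more than $u_ie/(a_ib_i)$ of the points $z_j$ with $j\in\Omega_i$.
\end{itemize}
Let $w_1\geq w_2\geq\cdots$ be the numbers $u_i,v_i$ arranged in decreasing order. There are $2\,\#J\geq\dim V$ of them.

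The next lemma says that a variety through an admissible point can have many symmetries only if its Hilbert function is correspondingly large.

\begin{lemma}\label{lemsym}
Let $Z\subset V$ be an irreducible variety of dimension $k\geq1$ containing an admissible point $z$, and let $H\subset\Gamma$ be the stabilizer of $Z$. Then, for a constant $c_0$ depending only on the fixed data,
\[
h_Z(t+c_0)\geq\#H\cdot\frac{t^k}{k!\,w_1\cdots w_k}\qquad\mbox{for all }t\geq0.
\]
\end{lemma}

\begin{proof}
Let $\xi_i\in\C(Z)^2$ be the pair of coordinate functions $(x_i,y_i)$, and let $\cK_i=\C(\xi_1,\ldots,\xi_{i-1})$. Let $k_i\in\{0,1,2\}$ be the transcendence degree of $\cK_i(\xi_i)$ over $\cK_i$. Then $\sum k_i=k$, and $k_i=0$ for $i\notin J$. Let $H_i$ be the subgroup of $H$ fixing each of $1,\ldots,i-1$. Let $O_i\subset\Omega_i$ be the orbit of $i$ under $H_i$, and put $o_i=\#O_i$. Then $\#H=\prod o_i$, and $H_i$ acts on $\C(Z)$ fixing $\cK_i$ pointwise.

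By a {\it cone} we mean the set of all products of one monomial, the apex, with the monomials in a given set of variables. Its dimension is the number of these variables, and its {\it density} is the reciprocal of the product of their weights. For each $i$, we choose a set $\cM_i$ of monomials in $x_i,y_i$ that are linearly independent over $\cK_i$. It will be a disjoint union of $k_i$-dimensional cones with apexes of bounded weight, and we write $\rho_i$ for the sum of their densities.

If $k_i=2$, we take all monomials. By \eqref{equv}, $\rho_i=1/(a_ib_i)\geq o_i/(u_iv_i)$.

If $k_i=0$, then (A1) shows that the function $x_i$ has at least $o_i$ conjugates over $\cK_i$. We take $1,x_i,\ldots,x_i^{o_i-1}$, so that $\rho_i=o_i$.

If $k_i=1$, the ideal of $\xi_i$ in $\cK_i[x,y]$ is generated by one polynomial $g$, of $(a_i,b_i)$-degree $e$, say. Applying $H_i$, we find that $g(\xi_j)=0$ for all $j\in O_i$. Thus the monomials of weight at most $e$ are linearly dependent on these $o_i$ points. This is a condition on the vanishing of minors, so it also holds at $z\in Z$, and (A2) gives $e/(a_ib_i)\geq o_i/u_i$. Let $x^\mu y^\nu$ be the leading monomial of $g$ in a monomial order refining the weight. Then
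\[
\frac{\mu}{b_i}+\frac{\nu}{a_i}=\frac{e}{a_ib_i}\geq\frac{o_i}{u_i}.
\]
We may choose $\mu'\leq\mu$ and $\nu'\leq\nu$, bounded in terms of the fixed data, such that $\mu'/b_i+\nu'/a_i\geq o_i/u_i$. We take the monomials not divisible by $x_i^{\mu'}y_i^{\nu'}$, which are independent modulo $g$. They form $\mu'$ cones in the variable $y_i$ and $\nu'$ cones in the variable $x_i$, so $\rho_i\geq o_i/u_i$.

The products of one monomial from each $\cM_i$ are linearly independent on $Z$. They form a disjoint union of $k$-dimensional cones, with apexes of weight at most some constant $c_0$, and with total density
\[
\prod_i\rho_i\geq\#H\prod_{k_i=1}\frac1{u_i}\prod_{k_i=2}\frac1{u_iv_i}\geq\frac{\#H}{w_1\cdots w_k}.
\]
By comparison with the volume of a simplex, such a cone of density $\rho$ contains at least $\rho t^k/k!$ monomials of weight at most $t+c_0$. The lemma follows.
\end{proof}

Passing to the quotient by $\Gamma$ divides the Hilbert function by $\#H$. This gives the count that we need.

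\begin{proposition}\label{propcount}
Consider the admissible points $z$ whose coordinates are algebraic integers with $|x_i|\leq X^{a_i}$ and $|y_i|\leq X^{b_i}$, and whose Galois conjugates all lie in $\Gamma z$. Their number is
\[
O_\epsilon\bigl(X^{\sum_{i\in J}(u_i+v_i)+\epsilon}\bigr).
\]
\end{proposition}

\begin{proof}
The ring of $\Gamma$-invariant polynomials is generated by finitely many orbit sums of monomials, say $\pi_1,\ldots,\pi_M$. Each $\pi_j$ is homogeneous of some weight $\omega_j>0$. The map $\pi=(\pi_1,\ldots,\pi_M)$ is finite, and its fibers are the orbits of $\Gamma$. Let $Y=\pi(V)$, and let $S$ be the image of the points being counted. For such a point $z$, the algebraic integer $\pi_j(z)$ is fixed by the Galois group. Hence it lies in $\Z$, and it is $O(X^{\omega_j})$. By Theorem~\ref{thdet}, it remains to verify \eqref{eqhyp}.

Let $W\subset Y$ be irreducible of dimension $k\geq1$, containing $\pi(z)$ for an admissible $z$. Then $\pi^{-1}(W)$ is the union of the translates of an irreducible variety $Z\subset V$ of dimension $k$, which we may take to contain $z$. The degree of $Z$ is bounded in terms of $\deg W$. Let $H$ be the stabilizer of $Z$. Choose a polynomial $\psi$, of degree bounded in terms of $\deg W$, that vanishes on every other translate of $Z$ but not on $Z$.

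By (A1), the stabilizer of $z$ in $\Gamma$ is trivial: if $i$ is the first index moved by $\gamma$, then $\gamma i\in\Omega_i$ and so $x_{\gamma i}\neq x_i$. Choose a linear form $\lambda$ taking distinct values on $\Gamma z$. To a polynomial $f$ we attach the $\#H$ invariants
\[
\sum_{\gamma\in\Gamma}(\lambda^j\psi f)\circ\gamma\qquad(0\leq j<\#H).
\]
On $Z$, only the terms with $\gamma\in H$ survive. The Vandermonde determinant of the functions $\lambda\circ\gamma$, for $\gamma\in H$, is nonzero on $Z$. Hence these invariants all vanish on $Z$ only if $f$ does.

An invariant of weight at most $t$ is a linear combination of monomials in the $\pi_j$ of weight at most $t$. Therefore $h_Z(t)\leq\#H\cdot h_W(t+c_1)$, where $c_1$ is bounded in terms of $\deg W$. Together with Lemma~\ref{lemsym}, this gives \eqref{eqhyp}.
\end{proof}

\section{Two small generators in general position}

The goal of this section is to find, in any primitive extension of number fields, two small integers whose conjugates do not crowd onto a curve of low degree. The two integers may have very different sizes. The following count of monomials makes this harmless.

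\begin{lemma}\label{lemmon}
Let $a,b,e>0$ and put $E=\frac e2\bigl(\frac1a+\frac1b\bigr)$. Let $R$ be the number of monomials in $x,y$ of $(a,b)$-degree at most $e$. If $R\geq3$, then $R\leq\frac12(E+1)(E+2)$.
\end{lemma}

\begin{proof}
We are counting the lattice points in a right triangle with legs $A=E+\kappa$ and $B=E-\kappa>0$, where $\kappa\geq0$. If $B<1$, then $3\leq R\leq A+1\leq2E+1$. Hence $E\geq1$, and so $2E+1\leq\frac12(E+1)(E+2)$.

Now suppose that $B\geq1$, and let $\phi$ be the fractional part of $B$. Counting by rows gives
\[
2R\leq2\sum_{j=0}^{B-\phi}\Bigl(1+A\Bigl(1-\frac jB\Bigr)\Bigr)
=(E+1)(E+2)-\kappa^2-\kappa-2\phi+\frac AB\,\phi(1-\phi).
\]
Since $A/B\leq1+2\kappa$, the last term is at most $\phi+\kappa/2$.
\end{proof}

Write $\Delta_K$ for the absolute discriminant of a number field $K$, and $\|\alpha\|$ for the largest absolute value of a conjugate of $\alpha$. Let $K/F$ be an extension of degree $m\geq2$ that is {\it primitive}, meaning that no field lies strictly between $F$ and $K$. A {\it block} is the set of the $m$ embeddings $K\to\C$ extending one embedding $\sigma$ of $F$. The group ${\rm Gal}(\overline\Q/\sigma F)$ acts on this block through a primitive permutation group $G$, which up to relabelling is the same for all blocks.

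\begin{proposition}\label{propgen}
Let $K/F$ be as above, and put $f=[F:\Q]$. There exist nonzero $x,y\in\cO_K$, with $K=F(x)$ and $\Tr_{K/F}(x)=\Tr_{K/F}(y)=0$, such that
\begin{equation}\label{eqsize}
\|x\|\,\|y\|\ll_{f,m}(\Delta_K/\Delta_F)^{\frac1{f(m-1)}}
\end{equation}
and such that the following holds for all $a,b>0$. Suppose that a nonzero polynomial of $(a,b)$-degree $e$ vanishes at $(\tau x,\tau y)$ for $j\geq2$ embeddings $\tau$ in one block, and put $E=\frac e2\bigl(\frac1a+\frac1b\bigr)$. Then
\begin{itemize}
\item[{\rm (a)}] $E\geq\beta(j/2)$;
\item[{\rm (b)}] if $G\supset A_m$, then $E\geq\min\{\beta(j),\beta(\lceil m/2\rceil+1)\}$.
\end{itemize}
\end{proposition}

\begin{proof}
The kernel $\Lambda$ of $\Tr_{K/F}$ on $\cO_K$ has rank $f(m-1)$. The image of $\cO_K$ under the trace lies between $m\cO_F$ and $\cO_F$, so $\Lambda$ has covolume $\asymp(\Delta_K/\Delta_F)^{1/2}$. For $1\leq i\leq m-1$, let $\alpha_i$ be a shortest element of $\Lambda$ outside the $F$-span of $\alpha_1,\ldots,\alpha_{i-1}$. Then $\|\alpha_i\|$ is at most the successive minimum of $\Lambda$ of index $f(i-1)+1$. Minkowski's second theorem gives $\prod_i\|\alpha_i\|^f\ll(\Delta_K/\Delta_F)^{1/2}$. Put $r=\lceil m/2\rceil$. Since $r-1\leq m-r$, we have
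\[
\bigl(\|\alpha_1\|\,\|\alpha_r\|\bigr)^{(m-1)/2}\leq\|\alpha_1\|^{r-1}\|\alpha_r\|^{m-r}\ll(\Delta_K/\Delta_F)^{1/(2f)}.
\]
We take $x=\alpha_1$ and $y=c_1\alpha_1+\cdots+c_r\alpha_r$, where the $c_i$ are bounded integers to be chosen. Then \eqref{eqsize} holds. Moreover $x\notin F$, so $K=F(x)$.

For a subset $O$ of a block, let ${\rm rk}(O)$ be the rank of the matrix with rows $(1,\tau\alpha_1,\ldots,\tau\alpha_r)$, for $\tau\in O$. Call $O$ {\it free} if ${\rm rk}(O)=\#O$. As $1,\alpha_1,\ldots,\alpha_r$ are independent over $F$, each block has a free subset $O_0$ of size $r+1$, and the translates of $O_0$ under $G$ are also free. They meet a given $O$ in $(r+1)\#O/m$ elements on average, so
\begin{equation}\label{eqrank}
{\rm rk}(O)\geq\#O/2.
\end{equation}
If $G\supset A_m$, then $G$ is transitive on the subsets of each size, and so
\begin{equation}\label{eqrankalt}
{\rm rk}(O)=\min\{\#O,\,r+1\}.
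\end{equation}
In all cases ${\rm rk}(O)\geq2$ when $\#O\geq2$, since the numbers $\tau x$ in a block are distinct.

Let $O$ be free, and let $\cM$ be a set of $\#O$ monomials in two variables that contains all divisors of its members. Consider the determinant of the values of $\cM$ at the points $(\tau x,y_\tau)$, for $\tau\in O$, where the $y_\tau$ are indeterminates. We claim that it is nonzero. Partition $O$ into sets $O^{(l)}$, where $\#O^{(l)}$ is the number of members of $\cM$ of degree $l$ in the second variable. Up to sign, the coefficient of $\prod_l\prod_{\tau\in O^{(l)}}y_\tau^l$ is the product over $l$ of the Vandermonde determinants of the $\tau x$ with $\tau\in O^{(l)}$. This proves the claim.

Since $O$ is free, the substitution $y_\tau=c_0+\sum_i c_i\,\tau\alpha_i$ yields a nonzero polynomial in $c_0,\ldots,c_r$. This polynomial does not involve $c_0$, because translation of the second variable acts unipotently on the span of $\cM$. There are $O_{f,m}(1)$ pairs $(O,\cM)$, and the polynomials have bounded degree. We may therefore choose bounded integers $c_1,\ldots,c_r$ at which none of them vanishes. The case $\cM=\{1,y\}$ shows that $y\neq0$.

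Now suppose that a nonzero polynomial of $(a,b)$-degree $e$ vanishes at $(\tau x,\tau y)$ for all $\tau$ in a set $O$ of size $j\geq2$. Let $\cM$ consist of the $R$ monomials of $(a,b)$-degree at most $e$. By the choice of $y$, the set $O$ has no free subset of size $R$. Thus $R\geq{\rm rk}(O)+1\geq3$. Lemma~\ref{lemmon} gives $E(E+3)\geq2\,{\rm rk}(O)$, that is, $E\geq\beta({\rm rk}(O))$. Parts (a) and (b) now follow from \eqref{eqrank} and \eqref{eqrankalt}.
\end{proof}

\section{Proof of the main results}

In this section, we combine Propositions~\ref{propcount} and~\ref{propgen}. We first record the numerical properties of the exponents \eqref{eqtheta} that we need.

\begin{lemma}\label{lemnum}
Let $m\geq2$ and $r=\lceil m/2\rceil$.
\begin{itemize}
\item[{\rm (a)}] We have $\frac23\sqrt{m+1}\leq\theta_m<\frac23\sqrt{m+4}$.
\item[{\rm (b)}] If $m\geq5$, then $2(r-1)+\sum_{i=r+1}^m\sqrt{4i+9}\leq(2m-2)\theta_m$.
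\end{itemize}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eqexcess}
(2m-2)\theta_m=\sum_{i=2}^m2\sqrt i+\sum_{i=2}^m\frac{(\sqrt i-q_{m,i})^2}{q_{m,i}}.
\end{equation}
The first sum is at least $\frac43(m^{3/2}-1)$. Hence $\frac32\theta_m\geq\sqrt m+1/(\sqrt m+1)\geq\sqrt{m+1}$.

By concavity and the trapezoid rule, the first sum is at most $\frac43m^{3/2}+\sqrt m-\frac73$. In the second sum, the terms with $q_{m,i}=\beta(i)$ have $i\leq9$, and they contribute less than $0.37$. Every other nonzero term has $q_{m,i}=B:=\beta(r+1)$ and $B^2<i\leq m\leq B^2+3B-2$. Such a term is at most $(i-B^2)^2/(4B^3)$, so together these contribute at most $\int_0^{3B}t^2\,dt/(4B^3)=9/4$. Thus, for $m\geq20$,
\[
\tfrac32(m-1)\theta_m\leq m^{3/2}+\tfrac34\sqrt m+0.22\leq\sqrt m\,(m+0.8)<(m-1)\sqrt{m+4},
\]
where the last step follows on squaring. For $m\leq19$, the upper bound in (a) is read off from the following values, which are rounded up.
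\begin{center}\small
\begin{tabular}{c|ccccccccc}
$m$ & 2&3&4&5&6&7&8&9&10\\
$\theta_m$ & 1.500&1.640&1.808&1.907&2.048&2.135&2.258&2.338&2.449\\ \hline
$m$ & 11&12&13&14&15&16&17&18&19\\
$\theta_m$ & 2.523&2.625&2.695&2.789&2.857&2.944&3.009&3.092&3.154
\end{tabular}
\end{center}

For (b), suppose first that $r\geq4$. Then
\[
\sum_{i=r+1}^m\bigl(\sqrt{4i+9}-2\sqrt i\bigr)\leq\int_r^{2r}\frac{9\,dt}{4\sqrt t}<2\sqrt r\leq\sum_{i=2}^r(2\sqrt i-2),
\]
where the terms $i=2,3,r$ already give the last inequality. So (b) follows from \eqref{eqexcess}. For $m=5$ and $m=6$, the left side of (b) is less than $14.4$ and $20.2$ respectively, while the right side exceeds $15.2$ and $20.4$.
\end{proof}

Both main theorems follow from the next proposition. In its proof we use Bochert's theorem \cite[Theorem 3.3B]{DM}: a primitive group of degree $m$ that does not contain $A_m$ has a set of at most $m/2$ points whose pointwise stabilizer is trivial. Such groups occur only for $m\geq5$.

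\begin{proposition}\label{proptower}
Let $K_0$ be a number field, let $n\geq2$, and let $\theta$ be the maximum of $\theta_m$ over the divisors $m\geq2$ of $n$. Then $K_0$ has $O_{K_0,n,\epsilon}(X^{\theta+\epsilon})$ extensions $K$ of degree $n$ with $\Delta_K<X$.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$, and let $X$ be large in terms of $\eta$, $n$, and $K_0$. Given $K$, choose a tower
\[
\Q=F_0\subset F_1\subset\cdots\subset F_t=K
\]
of primitive extensions passing through $K_0$, and put $m_l=[F_l:F_{l-1}]$. Let $x^{(l)},y^{(l)}$ be the integers that Proposition~\ref{propgen} provides for $F_l/F_{l-1}$. Let $a^{(l)}$ and $b^{(l)}$ be the least positive multiples of $\eta$ with $\|x^{(l)}\|\leq X^{a^{(l)}}$ and $\|y^{(l)}\|\leq X^{b^{(l)}}$. By \eqref{eqsize},
\begin{equation}\label{eqab}
[F_{l-1}:\Q]\,(m_l-1)\bigl(a^{(l)}+b^{(l)}\bigr)\leq\log_X(\Delta_{F_l}/\Delta_{F_{l-1}})+O(\eta).
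\end{equation}

We now set up the data of \S3. As index set we take all the embeddings of $F_1,\ldots,F_t$ into $\C$, listed field by field, and block by block within each field. If the group of a block of size $m$ does not contain $A_m$, we order the block so that its first $\lfloor m/2\rfloor$ members have trivial pointwise stabilizer in that group. Let $\Gamma$ be the permutation group induced by ${\rm Gal}(\overline\Q/\Q)$. An embedding $\tau$ of $F_l$ is given the weights $a^{(l)},b^{(l)}$ and the point $z_\tau=(\tau x^{(l)},\tau y^{(l)})$. Let $V$ be the space of configurations that sum to zero on each block, and let $J$ consist of all indices except the last one in each block. Then $z=(z_\tau)$ lies in $V$, and its Galois conjugates lie in $\Gamma z$.

An element of $\Gamma$ fixing every index before an embedding $\tau$ of $F_l$ fixes all embeddings of $F_{l-1}$. It therefore preserves the block of $\tau$, and it acts there through the group $G$ of that block. In particular, $\Omega_\tau$ lies in the block, and (A1) holds because $F_l=F_{l-1}(x^{(l)})$.

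It remains to choose $u_\tau$ and $v_\tau$. Fix a block, drop $l$ from the notation, and put $h=(a+b)/2$, so that $h^2\geq ab$. Let $\tau$ be the $i$th member of the block counted from the end, where $2\leq i\leq m$. Then $\#\Omega_\tau\leq i$. In the notation of Proposition~\ref{propgen}, condition (A2) asks that $j/E\leq u_\tau/h$ whenever a nonzero polynomial vanishes at $j\geq 1$ of the points indexed by $\Omega_\tau$. For $j=1$ this holds as soon as $u_\tau\geq\max\{a,b\}$, since then the polynomial is nonconstant and $e\geq\min\{a,b\}$. In particular, it holds if $u_\tau\geq2h$.

Suppose first that $G\supset A_m$. We take $u_\tau=hi/q_{m,i}$ and $v_\tau=hq_{m,i}$, so that \eqref{equv} holds. The function $j/\beta(j)=(\beta(j)+3)/2$ is increasing and equals $2$ at $j=2$. Hence $u_\tau\geq2h$, and Proposition~\ref{propgen}(b) gives $j/E\leq i/q_{m,i}$ for $2\leq j\leq i$. Thus (A2) holds. The sum of $u_\tau+v_\tau$ over the block is $(2m-2)\theta_mh$.

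Suppose next that $G\not\supset A_m$. For $i>\lceil m/2\rceil$, we take $u_\tau=h(\beta(i/2)+3)$ and $v_\tau=h\beta(i/2)$. Then $u_\tau v_\tau=ih^2$ and $u_\tau+v_\tau=h\sqrt{4i+9}$. Moreover, (A2) holds because Proposition~\ref{propgen}(a) gives $j/E\leq\beta(j/2)+3$ for $j\geq2$. For $i\leq\lceil m/2\rceil$, we have $\Omega_\tau=\{\tau\}$ by the choice of ordering, and we take $u_\tau=\max\{a,b\}$ and $v_\tau=\min\{a,b\}$. By Lemma~\ref{lemnum}(b), the sum of $u_\tau+v_\tau$ over the block is again at most $(2m-2)\theta_mh$.

Thus $z$ is admissible. The field $F_l$ contributes $[F_{l-1}:\Q]$ blocks, so \eqref{eqab} gives
\[
\sum_{\tau\in J}(u_\tau+v_\tau)\leq\sum_{l=1}^t\theta_{m_l}\log_X(\Delta_{F_l}/\Delta_{F_{l-1}})+O(\eta)\leq\theta+O(\eta).
\]
Indeed, the logarithms are nonnegative and sum to at most $1$, those with $F_l\subset K_0$ are $O(\eta)$, and $m_l$ divides $n$ for the others.

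As $K$ and $X$ vary, only $O_\eta(1)$ different sets of data arise. For each of them, Proposition~\ref{propcount} bounds the number of configurations $z$ by $O_\eta(X^{\theta+O(\eta)})$. The coordinates of $z$ generate the normal closure of $K$ over $\Q$, so each $z$ comes from $O(1)$ extensions $K/K_0$. Taking $\eta$ small in terms of $\epsilon$ completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmain}:}
Take $K_0=\Q$ in Proposition~\ref{proptower}. By Lemma~\ref{lemnum}(a), we have $\theta<\frac23\sqrt{n+4}$, and the strict inequality absorbs $\epsilon$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{threl}:}
Let $m\geq2$ be a proper divisor of $n$. Since $n\geq6$, we have $m+4\leq n/2+4\leq n+1$, and Lemma~\ref{lemnum}(a) gives $\theta_m<\theta_n$. Hence $\theta=\theta_n$ in Proposition~\ref{proptower}. $\Box$

\end{document}
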